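\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\D{\mathcal D}
\def\one{\mathbf 1}
\def\eps{\varepsilon}
\def\les{\lesssim}

\title{The Schr\"odinger equation with spatial white noise potential:\\ global solutions at every positive regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the cubic Schr\"odinger equation on the two dimensional torus with a white noise potential is almost surely globally well posed in $H^s$ for every $s\in(0,1)$. The data are arbitrary in the defocusing case, and have any mass below that of the Euclidean ground state in the focusing case. On the way we obtain the $L^4$ Strichartz estimate for the Anderson Hamiltonian with an arbitrarily small loss of derivatives.
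\end{abstract}

\noindent{\bf Mathematics Subject Classification}: 35Q55, 35R60, 60H17.\medskip

\noindent{\bf Key words}: Nonlinear Schr\"odinger equation, white noise, Strichartz estimates, low regularity.

\section{Introduction}

This paper concerns the Cauchy problem for cubic waves on $\T^2=(\R/2\pi\Z)^2$ in a disordered medium, modelled by a real spatial white noise $\xi$:
\begin{equation}\label{formal}
i\partial_tu=-\Delta u-(\xi-\infty)u-\lambda|u|^2u,\qquad u(0)=u_0 .
\end{equation}
The equation is focusing for $\lambda=1$ and defocusing for $\lambda=-1$. The noise has regularity just below $-1$. The symbol $\infty$ stands for a logarithmically divergent renormalization constant, which only affects the phase.

The first solutions were constructed by Debussche and Weber \cite{DW}, using the transformation $v=e^Yu$, $Y=\Delta^{-1}\xi$, of Hairer and Labb\'e \cite{HL}. They obtained global solutions when $e^Yu_0\in H^2$, provided in the focusing case that the mass is below a random threshold involving $\|e^{\pm2Y}\|_{L^\infty}$. Tzvetkov and Visciglia \cite{TV1,TV2} treated higher powers, and obtained in \cite{TV1} almost sure convergence of the regularized solutions. Gubinelli, Ugurcan and Zachhuber \cite{GUZ} worked instead with the Anderson Hamiltonian of Allez and Chouk \cite{AC}. For this operator, Zachhuber \cite{Z} and Mouzard and Zachhuber \cite{MZ} proved Strichartz estimates, which in $L^4_{t,x}$ lose slightly more than $1/4$ of a derivative. They deduced local well-posedness in $H^s$ for $\frac12<s<1$ and global well-posedness in the energy space. For the equation on the plane we refer to \cite{DLTV,MZ26}. We know of no local result for $s\le\frac12$ and of no global result below the energy space. Without noise, the equation is locally well posed for all $s>0$ by Bourgain \cite{B}. It is globally well posed in the same range, below the ground state mass if $\lambda=1$, by Herr and Kwak \cite{HK1,HK2}.

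We show that the same range is reached in the presence of the noise. Let $Q$ be the positive radial decaying solution of $\Delta Q-Q+Q^3=0$ on $\R^2$. Our main result, Theorem \ref{main}, says that almost surely \eqref{formal} is globally well posed for all data with
$$
e^Yu_0\in H^s,\quad 0<s<2,\qquad\text{and}\qquad \|u_0\|_{L^2}<\|Q\|_{L^2(\R^2)}\ \text{ if }\lambda=1 .
$$
For $s<1$ the first condition simply means $u_0\in H^s$, and we show that the $H^s$ norm grows sublinearly in time. The regularized solutions converge without loss of regularity. Since $L^2$ is the scaling critical space, every subcritical regularity below the energy space is covered.

The proof starts from the fact that, at frequency $M$ and on times $M^{-\delta}$, the Anderson group is close to the free group in operator norm. We obtain this from a random matrix bound on the first term of the Dyson series and a doubling argument. The idea is due to Black, Drogin and Hern\'andez \cite{BDH}, who used it for weak bounded random potentials. It yields the $L^4$ Strichartz estimate with an arbitrarily small loss (Theorem \ref{strichartz}).

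The global argument of \cite{HK1} needs estimates without loss on the much longer times $1/\ln M$, which we do not have. We replace it by an almost conservation law, in the spirit of the $I$-method \cite{CKSTT}, whose flux we estimate by the commutator argument of Constantin, E and Titi \cite{CET}. It shows that the $H^s$ norm is bounded by a \emph{power} of the space-time $L^4$ norm. It is then enough to bound the $L^4$ norm on polynomially short intervals. There the noise is negligible, and we follow \cite{HK2} in combining the inverse Strichartz theorem with the Euclidean results of Dodson \cite{D1,D2}. Uniqueness needs a separate normal form argument, because the small loss prevents a direct contraction.
\medskip

We write $H^{a,p}$ for the Bessel potential spaces on $\T^2$, $H^a=H^{a,2}$ and $C^a=B^a_{\infty,\infty}$. Product rules and Littlewood--Paley inequalities are used freely (see \cite{BCD}). The norms of $L^p(\T^2)$ and $L^p(I\times\T^2)$ are $\|\cdot\|_p$ and $\|\cdot\|_{p,I}$, and $\|\cdot\|$ is the operator norm on $L^2$. The projector on the Fourier modes $|k|\le N$ is $\one_N$. Sums over frequencies $K,L,M\ge1$ are dyadic. We fix a realization of $\xi$ for which Lemmas \ref{noise} and \ref{dyson} hold. Constants may depend on it and on fixed exponents, but never on the regularization parameter $\eps$.

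\section{Preliminaries}

As in \cite{DW} we take $\xi$ with zero average, since the constant mode only changes the phase. Let $\rho$ be smooth and compactly supported with integral one. For $0<\eps\le\frac14$ put
$$
\xi_\eps=\eps^{-2}\rho(\cdot/\eps)*\xi,\quad Y_\eps=\Delta^{-1}\xi_\eps,\quad C_\eps=\E|\nabla Y_\eps|^2=O(|\ln\eps|),\quad Z_\eps=|\nabla Y_\eps|^2-C_\eps,
$$
and let $Y_0=\Delta^{-1}\xi$. By \cite{HL} (see \cite[Lemma 2.1 and Remark 2.2]{DW}) there is a random distribution $Z_0$ such that, for $\kappa\in(0,1)$ and $p<\infty$, the quantity
$$
d_\eps=\|Y_\eps-Y_0\|_{C^{1-\kappa}}+\|Z_\eps-Z_0\|_{C^{-\kappa}}
$$
satisfies $\E d_\eps^p\le c\,\eps^{p\kappa/2}$.

\begin{Lemma}\label{noise}
Almost surely, for every $\kappa\in(0,1)$, we have $d_\eps\les\eps^{\kappa/4}$ for all $\eps\in(0,\frac14]$.
\end{Lemma}

\begin{proof}
Along $\eps_n=n^{-1/4}$ this follows from the Borel--Cantelli lemma. In between, we use $\eps_n-\eps_{n+1}\les\eps_n^5$ and $\|\partial_\eps Y_\eps\|_{C^1}+\|\partial_\eps Z_\eps\|_\infty\les\eps^{-3}$. The latter holds because $Y_0$ is bounded and $\E\|Y_0\|_\infty^2<\infty$.
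\end{proof}

We define the Anderson Hamiltonian through its form, as in \cite{MO}. For $\eps\in[0,\frac14]$ and $f,g\in e^{-Y_\eps}H^1$, write $\tilde f=e^{Y_\eps}f$, $\tilde g=e^{Y_\eps}g$ and
\begin{equation}\label{form}
\mathfrak a_\eps(f,g)=\int\nabla\tilde f\cdot\nabla\tilde g\,e^{-2Y_\eps}dx-\langle Z_\eps,fg\rangle+c_*\int fg\,dx .
\end{equation}
The middle term is $O(\|\tilde f\|_{H^{1/4}}\|\tilde g\|_{H^{1/4}})$. So we can fix $c_*$, independent of $\eps$, such that $\mathfrak a_\eps(f,\bar f)\simeq\|\tilde f\|_{H^1}^2$ and the associated real self-adjoint operator satisfies $A_\eps\ge1$. For $\eps>0$ we have $A_\eps=-\Delta-\xi_\eps+C_\eps+c_*$. We study
\begin{equation}\label{nls}
i\partial_tu=A_\eps u-\lambda F(u),\qquad F(u)=|u|^2u .
\end{equation}
The case $\eps=0$ is the meaning of \eqref{formal}. Up to complex conjugation and the factor $e^{-ic_*t}$, these are the equations of \cite{DW}.

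From now on we mostly omit the index $\eps$. Let $\D^s$ be the space with norm $\|A^{s/2}f\|_2$, and for $M\ge1$ let
$$
\Pi_M=M^2(M^2+A)^{-1},\qquad P_M=M^2(M^2-\Delta)^{-1}.
$$
The operator $P_M$ is the convolution with $M^2G(M\cdot)$, where $G\ge0$ has integral one on $\R^2$, decays exponentially, and has an integrable gradient. Points (a) and (b) below are well known; we include them to have uniformity in $\eps$.

\begin{Lemma}\label{operator}
Let $\kappa>0$, $p\in\{\frac43,2,4\}$ and $M\ge1$.
\begin{itemize}
\item[(a)] For $-1<s<2$, $\|f\|_{\D^s}\simeq\|e^Yf\|_{H^s}$. In particular $\D^s=H^s$ for $|s|<1$.
\item[(b)] $\|(A_\eps+i)^{-1}-(A_0+i)^{-1}\|\les\eps^c$ for some $c>0$.
\item[(c)] $\|\Pi_M-P_M\|_{L^p\to L^p}\les M^{-1+\kappa}$, and $\|\Pi_M\|_{L^p\to H^{a,p}}\les M^a$ for $0\le a\le\frac14$.
\item[(d)] For $\varphi\in C_c^\infty(\R)$ and $0\le a\le\frac1{40}$, $\|\varphi(A/M^2)-\varphi(-\Delta/M^2)\|_{L^2\to H^{a,4}}\les M^{-1/4}$.
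\end{itemize}
\end{Lemma}

\begin{proof}
Multiplication by $e^{\pm Y}$ is bounded on $H^{a,p}$ for $|a|<1$. Interpolation and duality then give (a) for $-1<s\le1$.

Let $\kappa$ be small and $B_\eps=2\nabla Y_\eps\cdot\nabla-Z_\eps+c_*$. This operator is bounded from $H^{1+\kappa,p}$ to $H^{-\kappa,p}$, and $B_\eps-B_0$ has norm $O(\eps^{\kappa/8})$ between these spaces. The resolvent $R=(M^2-\Delta)^{-1}$ maps $H^{a,p}$ to $H^{b,p}$ with norm $O(M^{b-a-2})$ if $0\le b-a\le2$. Hence $RB$ has norm $O(M^{-1+2\kappa})$ on $H^{1+\kappa,p}$. For $M\ge M_0$ we may therefore define $\tilde R=(1+RB)^{-1}R$, and
$$
\|\tilde R\|_{L^p\to H^{1+\kappa,p}}\les M^{-1+\kappa},\qquad \|\tilde R-R\|_{L^p\to L^p}=\|RB\tilde R\|_{L^p\to L^p}\les M^{-3+2\kappa}.
$$
We have $(M^2+A)^{-1}=e^{-Y}\tilde Re^Y$. This is a direct computation for $\eps>0$, and it follows for $\eps=0$ by passing to the limit in the weak formulation. This gives (b), first at the point $M_0^2$ and then at $i$ by the resolvent identity. If $1<s<2$ and $\kappa<\min(s-1,2-s)$, the same Neumann series shows that $\tilde R:H^{s-2}\to H^s$ is an isomorphism for $M$ large. This completes (a).

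The kernel of $P_M$ and $Y\in C^{1-\kappa}$ give $\|e^{-Y}P_Me^Y-P_M\|_{L^p\to L^p}\les M^{-1+\kappa}$. With interpolation for the second bound, (c) follows for $M\ge M_0$. For $M\le M_0$ it holds because $\Pi_M$ maps $H^{-1/2}$ to $H^{3/4}\subset H^{1/4,4}$.

For (d), choose $\psi\in C_c^\infty(\R)$ with $x\psi(x)=\varphi(1/x-1)$ on $(0,1]$. The operator to be estimated is
$$
\Pi_M\big(\psi(\Pi_M)-\psi(P_M)\big)+(\Pi_M-P_M)\psi(P_M).
$$
Since $\|e^{ir\Pi_M}-e^{irP_M}\|\le|r|\,\|\Pi_M-P_M\|$, Fourier inversion gives $\|\psi(\Pi_M)-\psi(P_M)\|\les M^{-1+\kappa}$. Both $\Pi_M$ and $\psi(P_M)$ map $L^2$ to $H^{1/2}\subset L^4$ with norm $O(M^{1/2})$. So the norm from $L^2$ to $L^4$ is $O(M^{-1/2+\kappa})$. By (a), the norm from $L^2$ to $H^{3/4}\subset H^{1/4,4}$ is $O(M^{3/4})$. We conclude by interpolation.
\end{proof}

The energy associated with \eqref{nls} is $\mathcal E(f)=\|f\|_{\D^1}^2-\frac\lambda2\|f\|_4^4$. We set $m_\lambda=\|Q\|_{L^2(\R^2)}$ if $\lambda=1$, and $m_\lambda=\infty$ if $\lambda=-1$.

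\begin{Lemma}\label{coercive}
If $\|f\|_2\le m<m_\lambda$, then $c\|f\|_{\D^1}^2-C\le\mathcal E(f)\le C\|f\|^2_{\D^1}$, where $c,C>0$ depend on $m$.
\end{Lemma}

\begin{proof}
Only the lower bound for $\lambda=1$ needs a proof. Let $\theta>0$. Take a smooth partition $\sum\chi_j^2=1$ by functions supported in small discs, on each of which every $Y_\eps$ oscillates by at most $\theta$. We apply Weinstein's inequality \cite{W} on $\R^2$, $\|g\|_{L^4}^2\le\sqrt2\,m_1^{-1}\|g\|_{L^2}\|\nabla g\|_{L^2}$, to $\chi_j\tilde f$. Then Cauchy--Schwarz gives
$$
\|f\|_4^2\le\sum_j\|\chi_jf\|_4^2\le(1+O(\theta))\frac{\sqrt2}{m_1}\|f\|_2\Big(\sum_j\|e^{-Y}\nabla(\chi_j\tilde f)\|_2^2\Big)^{1/2}.
$$
The last sum is at most $\|e^{-Y}\nabla\tilde f\|_2^2+C_\theta m^2\le(1+\theta)\|f\|_{\D^1}^2+C'_\theta m^2$. It remains to take $\theta$ small.
\end{proof}

\section{The linear case}

We compare $e^{-itA}$ with the free group, for which Herr and Kwak \cite[Theorem 1.2]{HK1} proved the following. With $\log=1+\ln^+$, if $\hat f$ is supported in a finite set $S\subset\Z^2$, then
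\begin{equation}\label{HK}
\|e^{it\Delta}f\|_{4,I}\les\|f\|_2\qquad\text{whenever }|I|\le1/\log\#S .
\end{equation}
Apart from Lemma \ref{noise}, randomness enters only through the next lemma.

\begin{Lemma}\label{dyson}
Almost surely, for every $\kappa>0$, all dyadic $N\ge1$ and $t\le1$, and all $\eps$,
$$
\Big\|\int_0^te^{-it'\Delta}\one_N\xi_\eps\one_Ne^{it'\Delta}dt'\Big\|\les N^\kappa t^{1/2}.
$$
\end{Lemma}

\begin{proof}
The function $\xi_\eps$ is an average of translates of $\xi$, and translations commute with $\Delta$ and $\one_N$. So it suffices to consider $\xi$ itself. Expanding $\xi$ in the real trigonometric basis, we write the operator as $X=\sum g_jX_j$, with independent standard Gaussians $g_j$ and Hermitian matrices $X_j$ of size $d\les N^2$. The matrix $\sum X_j^2$ is diagonal in the Fourier basis, with entries
$$
\frac1{(2\pi)^2}\sum_{|l|\le N,\ l\ne k}\Big|\int_0^te^{it'(|k|^2-|l|^2)}dt'\Big|^2\les N^\kappa\sum_{n\in\Z}\min(t,|n|^{-1})^2\les N^\kappa t .
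$$
Here we used that a circle $|l|^2=n\le N^2$ contains $O(N^\kappa)$ lattice points. The matrix Gaussian series inequality \cite{T} states that $\P(\|X\|\ge r)\le2d\exp(-r^2/(2\|\sum X_j^2\|))$. Thus $\P(\|X\|\ge N^\kappa t^{1/2})\les N^2e^{-cN^\kappa}$, which is summable over dyadic $N$ and dyadic $t\in[N^{-6},1]$. For $t<N^{-6}$ we use $\|\one_N\xi\one_N\|\les N^3$.
\end{proof}

\begin{Proposition}\label{close}
Let $\kappa>0$, $M\ge1$ and $|t|\le1$. If $f=\one_{[0,M^2]}(A)f$, then
$$
\|e^{-itA}f-e^{it\Delta}f\|_2\les M^\kappa|t|^{1/2-\kappa}\|f\|_2 .
$$
\end{Proposition}

\begin{proof}
We first reduce to a bounded potential of finite rank. Let $L\ge4$ be dyadic, $\eps'=\max(\eps,1/L)$ and $N=L^3$. Put $V_0=-\xi_{\eps'}+C_{\eps'}+c_*$, $V=\one_NV_0\one_N$ and $A'=-\Delta+V$. We have $\|V_0\|_\infty\les L^2$. Hence $(1-\one_N)(A_{\eps'}\pm i)^{-1}$ and $(1-\one_N)(A'\pm i)^{-1}$ have norm $O(L^2N^{-2})$. By the resolvent identity and Lemma \ref{operator}(b), the resolvents $R=(A+i)^{-1}$ and $R'=(A'+i)^{-1}$ satisfy $\|R-R'\|\les L^{-c}$ for some $c>0$. Differentiating $e^{-i(t-t')A}RR'e^{-it'A'}$ in $t'$ gives $\|e^{-itA}RR'-RR'e^{-itA'}\|\le|t|\,\|R-R'\|$. Therefore
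\begin{equation}\label{trunc}
\|(e^{-itA}-e^{-itA'})R^2\|\les L^{-c}.
\end{equation}

Next let $U(t)=e^{-it\Delta}e^{-itA'}$ and $X(t)=\int_0^te^{-it'\Delta}Ve^{it'\Delta}dt'$. Set $D(t)=\|U(t)-1\|$ and $r(t)=\|U(t)-1+iX(t)\|$. By Lemma \ref{dyson}, $\|X(t)\|\le\Lambda t^{1/2}$ for dyadic $t\le1$, with $1\le\Lambda\les L^\kappa$. Writing $U^\sharp=e^{-it\Delta}U(t)e^{it\Delta}$, and likewise $X^\sharp$, we have $U(2t)=U^\sharp U(t)$ and $X(2t)=X^\sharp+X(t)$. Thus
$$
r(2t)\le2r(t)+D(t)^2,\qquad D(t)\le\Lambda t^{1/2}+r(t).
$$
Choose $t_0=2^{-n}$ with $t_0\|V\|^2\le1$ and $n\les\ln L$. Then $r(t_0)\le t_0$, and $D(t)\le t^{1/2}$ for $t\le t_0$. By induction on $j\le n$, for $t=2^jt_0$ we get
$$
r(t)\le2(j+1)\Lambda^2t\quad\text{and}\quad D(t)\le2\Lambda t^{1/2},\qquad\text{as long as }2(n+1)\Lambda t^{1/2}\le1 .
$$
Since always $D\le2$, it follows that $D(t)\le4(n+1)\Lambda t^{1/2}$ for all dyadic $t\le1$. The function $D(t)=\|e^{-itA'}-e^{it\Delta}\|$ is even and subadditive, so $D(t)\les L^{2\kappa}|t|^{1/2}$ for all $|t|\le1$.

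With \eqref{trunc}, the quantity to be estimated is $O(L^{2\kappa}|t|^{1/2}+L^{-c}M^4)\|f\|_2$. We take $L\simeq(M^4/|t|)^{1/c}$ and rename $\kappa$.
\end{proof}

For a real $\chi\in C_c^\infty(\R)$ we define
$$
T_Mf(t)=e^{-itA}\chi(A/M^2)f,\qquad \Gamma_Mf(t)=\int_0^te^{-i(t-t')A}\chi^2(A/M^2)f(t')\,dt' .
$$
We denote by $T^0_M$ and $\Gamma^0_M$ the same operators with $-\Delta$ in place of $A$.

\begin{Proposition}\label{short}
Let $\delta\in(0,1]$ and $I=[0,\tau]$ with $\tau\le M^{-\delta}$. As operators from $L^2$, respectively $L^{4/3}(I\times\T^2)$, to $L^4(I\times\T^2)$, $T^0_M$ and $\Gamma^0_M$ have norm $O(1)$, while $T_M-T_M^0$ and $\Gamma_M-\Gamma_M^0$ have norm $O(M^{-\delta/4})$.
\end{Proposition}

\begin{proof}
We may assume that $M$ is large. Let $N=M^4$. By \eqref{HK}, $e^{it\Delta}\one_N$ is bounded from $L^2$ to $L^4(I\times\T^2)$, with a constant depending only on $\delta$. This gives the bound on $T^0_M$.

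Let $\|f\|_2=1$ and $u=T_Mf$. Cut $I$ into $2^j$ equal intervals. On each of them let $u_j$ be the free wave which equals $\one_Nu$ at the left endpoint. By Proposition \ref{close}, $u_{j+1}-u_j$ consists of $2^j$ free waves on disjoint intervals, each with $L^2$ norm $O(M^\kappa(2^{-j}\tau)^{1/2-\kappa})$. Since $u_j\to\one_Nu$, for $\kappa$ small we get
$$
\|\one_Nu-e^{it\Delta}\one_Nu(0)\|_{4,I}\les\sum_{j\ge0}2^{j/4}M^\kappa(2^{-j}\tau)^{1/2-\kappa}\les M^{-\delta/4}.
$$
Moreover $\|(1-\one_N)u(t)\|_4\les N^{-1/4}\|u(t)\|_{H^{3/4}}\les M^{-1/4}$. By Lemma \ref{operator}(d), $\|\one_Nu(0)-\chi(-\Delta/M^2)f\|_2\les M^{-1/4}$. This proves the bound on $T_M-T_M^0$.

The claims on $\Gamma^0_M$ and $\Gamma_M-\Gamma_M^0$ follow from the Christ--Kiselev lemma \cite{CK}, applied to $T_M^0T_M^{0*}$ and to $T_MT_M^*-T_M^0T_M^{0*}$.
\end{proof}

Here is the main result of this section. The device of summing over frequency dependent time intervals comes from \cite{BGT,KT}. It matters below that there is no loss on the forcing term.

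\begin{Theorem}\label{strichartz}
Let $0<\kappa\le\frac1{40}$, $0\le\alpha\le\kappa$ and $|I|\le1$. If $i\partial_tu=Au+f$ on $I$ in the sense of Duhamel's formula, then
$$
\|u\|_{L^4(I;H^{-\alpha,4})}\les\|u\|_{L^\infty(I;H^{\kappa-\alpha})}+\|f\|_{L^{4/3}(I;H^{-\alpha,4/3})}.
$$
In particular, $\|e^{-itA}u_0\|_{4,[0,1]}\les\|u_0\|_{H^\kappa}$ for every $\kappa>0$.
\end{Theorem}

\begin{proof}
Let $1=\sum_M\varphi_M$ be a smooth dyadic partition of $[0,\infty)$, with $\varphi_M=\varphi(\cdot/M^2)$ for $M\ge2$. Cut $I$ into $O(M^\kappa)$ intervals of length at most $M^{-\kappa}$. On each of them apply Proposition \ref{short} to $\varphi_M(A)u$, with a cutoff $\chi$ such that $\chi(\cdot/M^2)=1$ on the support of $\varphi_M$. Since $\ell^{4/3}\subset\ell^4$, we obtain
$$
\|\varphi_M(A)u\|_{4,I}\les M^{\kappa/4}\|\varphi_M(A)u\|_{L^\infty L^2}+\|\varphi_M(A)f\|_{4/3,I}.
$$
By Lemma \ref{operator}(d) and its dual, we may replace $\varphi_M(A)$ by $\varphi_M(-\Delta)$ in the first and last terms. The cost is $O(M^{-1/4})(\|u\|_{L^\infty L^2}+\|f\|_{L^{4/3}H^{-\alpha,4/3}})$. Now multiply by $M^{-\alpha}$ and take the $\ell^2$ norm in $M$. The Littlewood--Paley and Minkowski inequalities give the result, because $\frac43\le2\le4$.
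\end{proof}

\section{The nonlinear equation}

Let $0<s<1$. A \emph{solution} of \eqref{nls} on a compact interval $I$ is a function $u\in C(I;H^s)\cap L^4(I\times\T^2)$ which satisfies Duhamel's formula. This makes sense because $F(u)\in L^{4/3}(I;H^{-1/2})$. By Lemma \ref{operator}(c), $\Pi_K\to1$ strongly in $L^4$. Differentiating $\|\Pi_Ku\|_2^2$ and letting $K\to\infty$, we see that solutions conserve the mass.

We measure space-time regularity by
$$
\omega(K)=\sup_{|y|\le1/K}\|u(\cdot,\cdot+y)-u\|_{4,I}.
$$
For a general $y$ the increment is at most $(1+K|y|)\omega(K)$. Hence
\begin{equation}\label{incr}
\|(1-P_K)u\|_{4,I}\les\omega(K),\qquad\|(1-P_K)F(u)\|_{4/3,I}\les\|u\|_{4,I}^2\,\omega(K).
\end{equation}
The same holds with $\chi(-\Delta/K^2)$ in place of $P_K$, if $\chi\in C_c^\infty(\R)$ and $\chi(0)=1$. As in \cite{CET}, the commutator is quadratic in the increments:
\begin{equation}\label{cet}
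\|P_KF(u)-F(P_Ku)\|_{4/3,I}\les\|u\|_{4,I}\,\omega(K)^2 .
\end{equation}
Indeed, expand $F(u(x-y))$ around $z=P_Ku(x)$ and integrate against the kernel of $P_K$. The term linear in $h=u(x-y)-z$ vanishes, and the remainder is $O(|h|^2(|z|+|h|))$.

\begin{Proposition}\label{modulus}
Let $0<\kappa\le\min(s,\frac1{40})$ and $\mu(x)=\min(x,x^\kappa)$. There is $\eta>0$ such that every solution with $|I|\le1$ and $\|u\|_{4,I}\le\eta$ satisfies, for dyadic $K\ge1$,
$$
\omega(K)\les K^\kappa\sup_{t\in I}\|\mu(\sqrt A/K)u(t)\|_2+K^{-1+\kappa}.
$$
\end{Proposition}

\begin{proof}
Let $b(L)=\|(1-P_L)u\|_{4,I}$. Theorem \ref{strichartz} applied to $(1-\Pi_L)u$, Lemma \ref{operator}(c) and \eqref{incr} give
$$
b(L)\les\|(1-\Pi_L)u\|_{L^\infty\D^\kappa}+\eta^2\omega(L)+L^{-1+\kappa}.
$$
We have $P_{2L}-P_L=\frac34P_{2L}(1-P_L)$ and $\|\nabla P_{2L}\|_{L^4\to L^4}\les L$. Telescoping therefore gives $\omega(L)\les L^{-1}+\sum_{L'\le L}(L'/L)b(L')$. So $\Omega=\max_{L\le K}(L/K)^{1-\kappa}\omega(L)$ satisfies
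$$
\Omega\les\max_{L\le K}(L/K)^{1-\kappa}\|(1-\Pi_L)u\|_{L^\infty\D^\kappa}+\eta^2\Omega+K^{-1+\kappa}.
$$
We absorb $\eta^2\Omega$, and conclude with the inequality $(L/K)^{1-\kappa}x^{2+\kappa}/(L^2+x^2)\le K^\kappa\mu(x/K)$, valid for $L\le K$.
\end{proof}

In particular, subdividing $I$, we have for every $\kappa>0$ and $K\ge1$
\begin{equation}\label{mod}
\omega(K)\les\big(1+\|u\|_{L^\infty H^s}\big)K^{\kappa-s},
\end{equation}
with a constant depending on a bound for $|I|+\|u\|_{4,I}$.

We come to the almost conservation law. Let $a_K(f)=K^{-1}\|\Pi_Kf\|_{\D^1}$. By the spectral theorem, for dyadic $K$,
\begin{equation}\label{tails}
\sum_{L\ge K}L^{2s}a_L(f)^2\simeq\big\|\min(1,\sqrt A/K)^{1-s}f\big\|_{\D^s}^2=:\mathcal T_K(f).
\end{equation}

\begin{Proposition}\label{flux}
Let $m<m_\lambda$ and $\gamma>\max(s,1-s)$. Let $u$ be a solution on $[0,T]$ with $\|u_0\|_2\le m$, and put $n=1+T+\|u\|_{4,[0,T]}^4$. There is $\nu>0$ such that, for $t\in[0,T]$ and dyadic $K\ge Cn^{1/\nu}$,
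$$
\|u(t)\|_{H^s}\le Cn^\gamma,\qquad\mathcal T_K(u(t))\le C\mathcal T_K(u_0)+CnK^{-\nu}.
$$
The constant $C$ depends on $u$ only through $m$ and a bound on $\|u_0\|_{H^s}$.
\end{Proposition}

\begin{proof}
Take $\kappa$ so small that $\nu=\min(s,1-s)-3\kappa$ is positive and $s(1-s)/\nu\le\gamma$. Let $B$ and a dyadic $K_0$ be chosen below, and assume that on $[0,t]$
\begin{equation}\label{boot}
\sup_{K\ge K_0}K^sa_K(u)\le B .
\end{equation}
Cut $[0,t]$ into $O(n)$ intervals $I$ to which Proposition \ref{modulus} applies, and fix $K\ge K_0$. For the moment, constants may depend on $B$. We have $\|\mu(\sqrt A/K)u\|_2^2\simeq\sum_{L\ge K}(L/K)^{2\kappa}a_L(u)^2\les K^{-2s}$. Hence $\omega(K)\les K^{\kappa-s}$ on each $I$.

The function $v=\Pi_Ku$ is continuous in $\D^2$ and satisfies $\partial_tv=-i(Av-\lambda F(v))+i\lambda D$, where $D=\Pi_KF(u)-F(v)$. Therefore
$$
\frac d{dt}\mathcal E(v)=2\,\mathrm{Re}\int\big(Av-\lambda F(v)\big)\,\overline{i\lambda D}\,dx .
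$$
By \eqref{incr}, \eqref{cet} and Lemma \ref{operator}(c),
$$
\|D\|_{4/3,I}\les K^{2\kappa-2s}+K^{-1+\kappa},\qquad\|Av\|_{4,I}=K^2\|(1-\Pi_K)u\|_{4,I}\les K^{2-s+\kappa}.
$$
Since $\D^1\subset L^p$ for all $p<\infty$, H\"older's inequality gives
$$
\|F(v)\|_{4,I}\les\|v\|_{4,I}^{1-\kappa}\|v\|_{L^\infty\D^1}^{2+\kappa}\les K^{(1-s)(2+\kappa)}\le K^{2-s+\kappa}.
$$
So $\mathcal E(v)$ varies by $O(K^{2-2s-\nu})$ on each $I$. By Lemma \ref{coercive},
\begin{equation}\label{step}
K^{2s}a_K(u(t))^2\le C_1K^{2s}a_K(u_0)^2+C_1K^{2s-2}+C(B)nK^{-\nu},
\end{equation}
where $C_1\ge1$ does not depend on $B$.

Choose $B$ with $B^2\ge4\big(C_1\sup_KK^{2s}a_K(u_0)^2+C_1+1\big)$, and let $K_0$ be the least dyadic number with $C(B)nK_0^{-\nu}\le1$. Then \eqref{step} improves \eqref{boot} to $B/2$. The left side of \eqref{boot} is continuous in time, so \eqref{boot} and \eqref{step} hold on $[0,T]$. Summing \eqref{step} gives the bound on $\mathcal T_K$. Finally,
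$$
\|u\|_{\D^s}\les\mathcal T_{K_0}(u)^{1/2}+\|\Pi_{K_0}u\|_{\D^s}\les1+m^{1-s}\big(K_0a_{K_0}(u)\big)^s\les K_0^{s(1-s)}\les n^\gamma.\qedhere
$$
\end{proof}

It remains to bound the $L^4$ norm. For this we use two deep results on the equation without noise.

\medskip\noindent
\emph{The inverse Strichartz theorem} \cite[Theorem 1.4]{HK2}. For every $\eta>0$ there are $\delta,c>0$ with the following property. Suppose that $\hat f$ has finite support $S$ and $\|e^{it\Delta}f\|_{4,[0,\delta/\log\#S]}\ge\eta\|f\|_2$. Then $|\langle\psi,e^{it_0\Delta}f\rangle|\ge c\|f\|_2$ for some $t_0\in[0,2\pi)$ and some wave packet $\psi(x)=N^{-1}e^{ik\cdot x}\mathcal K_N(x-x_0)$. Here $N$ is dyadic, $k\in\Z^2$, and $\mathcal K_N$ is the kernel of a smooth Littlewood--Paley projector at frequency $N$.

\medskip\noindent
\emph{Dodson's theorem} \cite{D1,D2}. If $m<m_\lambda$, every solution $U\in C_tL^2_x\cap L^4_{t,x}$ of $i\partial_tU+\Delta U=-\lambda F(U)$ on $\R^2$ with $\|U(t)\|_{L^2}\le m$ satisfies $\|U\|_{L^4_{t,x}}\le C(m)$, whatever the time interval.

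\medskip
The next statement is a form of the transference from $\R^2$ to $\T^2$ on which \cite{HK2} is based. We need it for approximate solutions, so we give a proof.

\begin{Proposition}\label{free}
For $m<m_\lambda$ there is $C_0$ with the following property. Let $I_n=[0,\tau_n]$ with $\tau_n\log M_n\to0$. Let $i\partial_tw_n+\Delta w_n=-\lambda f_n$ on $I_n$, where $w_n$ and $f_n$ have Fourier support in $\{|k|\les M_n\}$. Assume that
$$
\|w_n(0)\|_2\le m,\qquad\sup_n\|w_n\|_{4,I_n}<\infty,\qquad\|f_n-F(w_n)\|_{4/3,I_n}\to0 .
$$
Then $\limsup\|w_n\|_{4,I_n}\le C_0$.
\end{Proposition}

\begin{proof}
We pass to subsequences freely, and extend all functions by zero outside $I_n$. The mass identity gives $\sup_t\|w_n(t)\|_2\le m+o(1)$. By \eqref{HK} and the Christ--Kiselev lemma, the homogeneous and retarded $L^4$ Strichartz estimates hold on $I_n$ without loss at frequencies $O(M_n)$.

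A \emph{frame} is a sequence $(N_n,t_n,x_n,k_n)\in[1,\infty)\times\R\times\T^2\times\Z^2$ with $N_n\to\infty$ and $N_n\les M_n$. For a function $\theta(\sigma,y)$ on $\R\times\R^2$ put
$$
\Phi_n\theta(t,x)=N_ne^{i(k_n\cdot x-|k_n|^2t)}\sum_{l\in2\pi\Z^2}\theta\big(N_n^2(t-t_n),\,N_n(x+l-x_n-2k_n(t-t_n))\big).
$$
This map sends free waves to free waves. If $\theta$ has compact support, it preserves the $L^4$ norm for $n$ large. For $g$ on $\R\times\T^2$, let $\Phi_n^*g$ be its expression in the variables $(\sigma,y)$, that is $\iint\Phi_n^*g\,\bar\theta=N_n^2\iint g\,\overline{\Phi_n\theta}$.

Call a sequence $(g_n)$ \emph{concentrated} if, for every $\eta>0$, every subsequence has a further subsequence along which
\begin{equation}\label{conc}
\limsup\Big\|g_n-\sum_j\Phi^j_n\theta^j\Big\|_{4,\R}\le\eta
\end{equation}
for finitely many frames $\Phi^j$ and functions $\theta^j\in C_c(\R\times\R^2)$. This property is stable under bounded finite linear combinations, under restriction to time intervals, and under approximation in $L^4$.

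\smallskip\noindent
\emph{Step 1: wave packets.} Let $\hat\phi\in C_c^\infty(\R^2)$ and $W_n=\Phi_n(e^{i\sigma\Delta}\phi)$, so that $\|W_n(t)\|_2\les1$. By Dirichlet's principle, every $t$ lies in an arc $|t-t_n-2\pi a/q|\les1/(qN_n)$ with $(a,q)=1$ and $q\les N_n$. On this arc, Bourgain's kernel bound \cite[Lemma 3.18]{B} gives
$$
\|W_n(t)\|_\infty\les\frac{N_n}{q\,(1+N_n^2|t-t_n-2\pi a/q|)} .
$$
So the arc contributes $O(q^{-2})$ to $\iint|W_n|^4$. For dyadic $q_0$, at most $O(1+q_0^2\tau_n)$ arcs with $q\simeq q_0$ meet $I_n$. For fixed $L$ and large $n$, at most one arc with $q\le L$ does. Let $E_L$ be the set of $t$ such that $|t-t_n-2\pi a/q|\le LN_n^{-2}$ for some $a$ and some $q\le L$. Summing over the arcs, we get for $n$ large
$$
\|W_n\|^4_{4,I_n\setminus E_L}\les L^{-1}+\tau_n\log N_n .
$$

By periodicity we may assume that $t_n\to t_\infty$. If $t_\infty\notin2\pi\mathbb Q$, then $W_n\to0$ in $L^4(I_n\times\T^2)$. If $t_\infty=0$, only $a=0$ is relevant. Since $e^{i\sigma\Delta}\phi$ is uniformly Schwartz for $|\sigma|\le L$, there are then compactly supported cutoffs $\zeta_L\uparrow1$ such that
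\begin{equation}\label{extinct}
\lim_{L\to\infty}\limsup_n\big\|\Phi_n\big((1-\zeta_L)e^{i\sigma\Delta}\phi\big)\big\|_{4,I_n}=0 .
\end{equation}
If $t_\infty\in2\pi\mathbb Q$, the operator $e^{-it_\infty\Delta}$ has a periodic symbol, so it is a finite linear combination of translations. This reduces to the case $t_\infty=0$. In all cases $\one_{I_n}W_n$ is concentrated.

\smallskip\noindent
\emph{Step 2: $(w_n)$ is concentrated.} Consider first $e^{it\Delta}\phi_n$, with $\phi_n$ bounded in $L^2$ and of frequency $O(M_n)$. If its $L^4$ norm on $I_n$ exceeds $\eta$, the inverse theorem gives a function $e^{-it_0\Delta}\psi$ whose correlation with $\phi_n$ is at least $c(\eta)$. Comparing Fourier supports and sizes shows that $N+|k|\le C(\eta)M_n$. We subtract from $\phi_n$ its orthogonal projection on this function, and repeat. Each step removes a fixed amount of mass, so the process stops after $O_\eta(1)$ steps. Packets with $N$ bounded tend to $0$ in $L^4$ because $\tau_n\to0$. By Poisson's formula the others are of the type treated in Step 1. Hence $\one_{I_n}e^{it\Delta}\phi_n$ is concentrated.

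Now cut $I_n$ into $r$ intervals $J$ carrying equal parts of $\|f_n\|_{4/3,I_n}^{4/3}$. On each $J$, $w_n$ is a free wave of the above type plus an error $O(r^{-3/4})$ in $L^4(J\times\T^2)$. The total error is $O(r^{-1/2})$, so $(w_n)$ is concentrated.

\smallskip\noindent
\emph{Step 3: orthogonal frames.} Two frames are \emph{orthogonal} if $\|\Phi_n\theta\cdot\Phi_n'\theta'\|_{2,\R}\to0$ for all $\theta,\theta'\in C_c$. This is the case if one of the quantities
$$
\Big|\ln\frac{N_n}{N_n'}\Big|,\qquad N_n^2|t_n-t_n'|,\qquad\frac{|k_n-k_n'|}{N_n},\qquad N_n\,\mathrm{dist}\big(x_n+2k_n(t_n'-t_n),x_n'\big)
$$
tends to infinity while the preceding ones stay bounded. For the first this is scaling, and for the second and fourth the supports are disjoint. For the third, the supports meet during a time $O(N_n^{-1}|k_n-k_n'|^{-1}+N_n^{-3})=o(N_n^{-2})$. If all four stay bounded, then along a subsequence every $\Phi_n'\theta'$ equals some $\Phi_n\theta$ up to $o(1)$ in $L^4$.

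A diagonal extraction thus gives an at most countable family of pairwise orthogonal frames $\Phi^j$ with which \eqref{conc} holds for $w_n$ and every $\eta$. It follows from \eqref{conc} and orthogonality that $\Phi_n^{j*}w_n$ is Cauchy in $L^2_{\rm loc}$. Let $U^j$ be its limit. Then $F(\Phi_n^{j*}w_n)\to F(U^j)$ weakly in $L^{4/3}_{\rm loc}$. Let $U_0^j$ be the weak limit of $\Phi_n^{j*}(\one_{I_n}e^{it\Delta}w_n(0))$.

By orthogonality, for finite sums,
$$
\Big\|\sum\Phi_n^j\theta^j\Big\|_{4,\R}^4\to\sum\|\theta^j\|_{L^4}^4,\qquad\Big\|\sum F(\Phi_n^j\theta^j)\Big\|_{4/3,\R}^{4/3}\to\sum\|\theta^j\|_{L^4}^4 .
$$
Testing against $\sum F(\Phi_n^j\theta^j)$, we see that $\sum\|G^j\|_{L^4}^4\le\limsup\|g_n\|_{4,\R}^4$ whenever $\Phi_n^{j*}g_n\rightharpoonup G^j$ for all $j$. We apply this to the remainder in \eqref{conc}, letting $\eta\to0$, and to the free wave. This gives
\begin{equation}\label{bessel}
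\limsup\|w_n\|_{4,I_n}^4\le\sum_j\|U^j\|_{L^4}^4,\qquad\sum_j\|U_0^j\|_{L^4}^4\les m^4 .
\end{equation}

\smallskip\noindent
\emph{Step 4: the limits.} Fix $j$ and drop it from the notation. We may assume that $N_n^2(I_n-t_n)$ converges to an interval $J$ with non-empty interior, since otherwise $U=0$. In particular $t_n\to0$. On $J$, both $U$ and $U_0$ have norm at most $m$ in $L^\infty_\sigma L^2_y$, and $U_0$ is a free wave.

Take $\theta$ whose Fourier transform in $y$ belongs to $C_c^\infty(\mathring J\times\R^2)$, and let $\Theta(\sigma)=\int_\sigma^\infty e^{i(\sigma-\sigma')\Delta}\theta(\sigma')d\sigma'$. Duhamel's formula gives, for $n$ large,
$$
N_n^2\int_{I_n}\!\int\big(w_n-e^{it\Delta}w_n(0)\big)\,\overline{\Phi_n\theta}=i\lambda\int_{I_n}\!\int f_n\,\overline{\Phi_n\Theta}.
$$
To the left of the support of $\theta$, $\Theta$ is a free wave as in Step 1. By \eqref{extinct} we may therefore truncate $\Theta$ to a compact set and pass to the limit. We obtain
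$$
U(\sigma)=U_0(\sigma)+i\lambda\int_{\inf J}^\sigma e^{i(\sigma-\sigma')\Delta}F(U(\sigma'))\,d\sigma',\qquad\sigma\in J .
$$
Dodson's theorem gives $\|U\|_{L^4}\le C(m)$. If $\|U_0\|_{L^4}$ is below a universal constant, the Euclidean Strichartz estimate and a continuity argument give $\|U\|_{L^4}\le2\|U_0\|_{L^4}$. In both cases $\|U\|_{L^4}\le C'(m)\|U_0\|_{L^4}$, and \eqref{bessel} concludes the proof.
\end{proof}

\begin{Proposition}\label{L4}
Let $m<m_\lambda$ and $\delta\in(0,1]$. Every solution of \eqref{nls} on $[0,T]$ with $\|u_0\|_2\le m$ and $\|u\|_{L^\infty H^s}\le R$, $R\ge1$, satisfies $\|u\|_{4,[0,T]}^4\les1+TR^\delta$.
\end{Proposition}

\begin{proof}
It suffices to show that, for $R$ large, $\|u\|_{4,I}\le C_0+1$ whenever $|I|\le R^{-\delta}$. If this fails, there are $R_n\to\infty$, parameters $\eps_n$, and solutions $u_n$ on intervals $I_n=[0,\tau_n]$ such that
$$
\tau_n\le R_n^{-\delta},\qquad\|u_n(0)\|_2\le m,\qquad\|u_n\|_{L^\infty H^s}\le R_n,\qquad\|u_n\|_{4,I_n}=C_0+1 .
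$$
Let $M=M_n=R_n^{4/s}$, so that $\tau_n\le M^{-\delta s/4}$. By \eqref{mod}, the modulus of $u_n$ satisfies $\omega(M)\to0$. Take $\chi\in C_c^\infty(\R)$ with $0\le\chi\le1=\chi(0)$, and set
$$
\phi_n=\chi(A/M^2)u_n(0),\qquad w_n=T_M^0\phi_n+i\lambda\Gamma_M^0F(u_n),\qquad f_n=\chi^2(-\Delta/M^2)F(u_n).
$$
We have $\chi^2(A/M^2)u_n=T_M\phi_n+i\lambda\Gamma_MF(u_n)$. Proposition \ref{short}, Lemma \ref{operator}(d) and \eqref{incr} then give $\|u_n-w_n\|_{4,I_n}\to0$ and $\|f_n-F(u_n)\|_{4/3,I_n}\to0$. So $w_n$ satisfies the assumptions of Proposition \ref{free}, while $\|w_n\|_{4,I_n}\to C_0+1$. This is a contradiction.
\end{proof}

\begin{Corollary}\label{apriori}
Let $m<m_\lambda$ and $\gamma>\max(s,1-s)$. Every solution on $[0,T]$ with $\|u_0\|_2\le m$ satisfies
$$
\|u\|_{L^\infty([0,T];H^s)}\le C(1+T)^\gamma,\qquad\|u\|_{4,[0,T]}\le C(T),
$$
where the constants depend on $u$ only through $m$ and a bound on $\|u_0\|_{H^s}$.
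\end{Corollary}

\begin{proof}
Let $R=1+\|u\|_{L^\infty H^s}$, which is finite, and let $\max(s,1-s)<\gamma'<\gamma$. Propositions \ref{flux} and \ref{L4} give $R\les((1+T)R^\delta)^{\gamma'}$. We take $\delta$ small, and then apply Proposition \ref{L4} once more.
\end{proof}

We now turn to uniqueness. In the $L^2$ estimate for a difference, the only term which survives is non-resonant, and this compensates for the loss in Theorem \ref{strichartz}.

\begin{Proposition}\label{unique}
Two solutions of \eqref{nls} with the same initial datum coincide.
\end{Proposition}

\begin{proof}
It suffices to prove this on a short interval $I=[0,\tau]$. By \eqref{mod}, the two solutions $u,u'$ satisfy $\omega(K)\les K^{-\beta}$ with $\beta=s/2$. Let $\alpha=\beta/32$. Then
$$
\vartheta=\|u\|^2_{L^4(I;H^{\alpha,4})}+\|u'\|^2_{L^4(I;H^{\alpha,4})}
$$
tends to $0$ with $\tau$. The difference $w=u-u'$ solves $i\partial_tw=Aw+f$, where
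$$
f=-\lambda(|u|^2+|u'|^2)w-\lambda uu'\bar w .
$$
Put $d=\|w\|_{L^\infty L^2}$ and $X=\|w\|_{L^4H^{-\alpha,4}}$. The fractional Leibniz rule and duality give $H^{\alpha,4}\cdot H^{\alpha,4}\subset H^\alpha$ and $H^\alpha\cdot H^{-\alpha,4}\subset H^{-\alpha,4/3}$. Hence $\|f\|_{L^{4/3}H^{-\alpha,4/3}}\les\vartheta X$. For $\tau$ small, Theorem \ref{strichartz} with $\kappa=\alpha$ yields
$$
X+\|f\|_{L^{4/3}H^{-\alpha,4/3}}\les d .
$$

The mass identity for $w$ gives $\|w(t)\|_2^2\le2|\int_0^t\!\int\overline{uu'}\,w^2|$. We write
$$
w^2=(\Pi_1w)^2+\sum_Mp_Mq_M,\qquad p_M=(\Pi_{2M}-\Pi_M)w,\qquad q_M=(\Pi_{2M}+\Pi_M)w,
$$
and set $S_M=\int_0^t\!\int\overline{uu'}\,p_Mq_M$. By the dual of Lemma \ref{operator}(c), $\|\Pi_Mw\|_{4,I}\les M^\alpha d$. Thus $|S_M|\les\vartheta M^{2\alpha}d^2$, and the term $(\Pi_1w)^2$ contributes $O(\vartheta d^2)$. We claim that also
\begin{equation}\label{nonres}
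|S_M|\les M^{-2\alpha}d^2 .
\end{equation}
Summing the smaller of the two bounds then gives $d^2\les\vartheta^{1/2}d^2$, so that $d=0$ for $\tau$ small.

To prove \eqref{nonres}, let $L=M^{1/8}$ and $u_L=\chi(-\Delta/L^2)\Pi_Lu$, with $\chi\in C_c^\infty(\R)$ and $\chi(0)=1$. Define $u'_L$ likewise, and put $W=\overline{u_Lu_L'}$. By \eqref{incr} and Lemma \ref{operator}(c), $\|\overline{uu'}-W\|_{2,I}\les L^{-\beta}=M^{-4\alpha}$. So we may replace $\overline{uu'}$ by $W$ in $S_M$. Bernstein's inequality and the equation give
$$
\|W\|_{L^\infty_{t,x}}+\|\nabla W\|_{L^\infty_{t,x}}+\|\partial_tW\|_{L^1L^\infty}\les L^4=M^{1/2}.
$$
Let $g=A^{-1}p_M=\frac34M^{-2}\Pi_{2M}\Pi_Mw$ and $q=q_M$. For $j=0,1$ we have $\|g\|_{\D^j}\les M^{j-2}d$ and $\|q\|_{\D^j}\les M^jd$. Since $H^{-\alpha,4/3}\subset H^{-1/2-\alpha}$, the functions $g$ and $q$ solve the linear equation with forcing terms of size $O(M^{-1}d)$ and $O(Md)$ in $L^1L^2$, respectively. Integrating $\frac d{dt}\int Wgq$ in time, we find
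$$
\Big|\int_0^t\!\int W\,(q\,Ag+g\,Aq)\Big|\les M^{-1/2}d^2 .
$$
On the other hand, by \eqref{form},
$$
\int W\,(g\,Aq-q\,Ag)=\mathfrak a(Wg,q)-\mathfrak a(Wq,g)=\int\nabla W\cdot(\tilde g\nabla\tilde q-\tilde q\nabla\tilde g)\,e^{-2Y}=O(M^{-1/2}d^2).
$$
As $Ag=p_M$, these two estimates prove \eqref{nonres}.
\end{proof}

We can now state and prove the main result.

\begin{Theorem}\label{main}
Let $\lambda=\pm1$. Almost surely, the following holds for every $s\in(0,2)$.
\begin{itemize}
\item[(i)] Let $\eps\in[0,\frac14]$ and $e^{Y_\eps}u_0\in H^s$, with $\|u_0\|_{L^2}<\|Q\|_{L^2(\R^2)}$ if $\lambda=1$. Then \eqref{nls} has a unique solution $u$ with $u(0)=u_0$ such that
$$
e^{Y_\eps}u\in C(\R;H^s),\qquad u\in L^4_{\rm loc}(\R\times\T^2).
$$
\item[(ii)] Let $u$ be such a solution for $\eps=0$. Let $u_n$ be solutions with parameters $\eps_n\ge0$ tending to $0$, and assume that $e^{Y_{\eps_n}}u_n(0)\to e^{Y_0}u_0$ in $H^s$. Then $e^{Y_{\eps_n}}u_n\to e^{Y_0}u$ in $C([-T,T];H^s)$ for every $T$. In particular, the flow is continuous.
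\item[(iii)] If $s<1$, the factors $e^{Y}$ may be omitted in (i) and (ii). Moreover, $\|u(t)\|_{H^s}\le C(1+|t|)^\gamma$ for every $\gamma>\max(s,1-s)$.
\end{itemize}
\end{Theorem}

\begin{proof}
By complex conjugation we only need to consider $t\ge0$. Uniqueness is Proposition \ref{unique}, and (iii) follows from Lemma \ref{noise} and Corollary \ref{apriori}.

\smallskip\noindent
\emph{The case $s<1$.} Let $u_n$ be solutions on $[0,T]$ with parameters $\eps_n$, where either $\eps_n\to\eps=0$ or $\eps_n=\eps$ for all $n$. Assume that $u_n(0)\to u_0$ in $H^s$. We show that $u_n$ converges in $C([0,T];H^s)$ to a solution with parameter $\eps$ and datum $u_0$. Below, $A$, $\D^s$ and $\mathcal T_K$ refer to $\eps_n$.

By Corollary \ref{apriori}, $u_n$ is bounded in $L^\infty H^s$ and in $L^4$. Fix $s'\in(s,1)$. The data are arbitrarily close in $H^s$ to a bounded subset of $H^{s'}$, so $\sup_n\mathcal T_K(u_n(0))\to0$ as $K\to\infty$. Proposition \ref{flux} then gives
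\begin{equation}\label{tight}
\lim_{K\to\infty}\ \sup_n\ \sup_{t\le T}\big\|\one_{(K^2,\infty)}(A)u_n(t)\big\|_{\D^s}=0 .
\end{equation}
The complementary part is bounded in $\D^{s'}$ for each $K$. Hence all the $u_n(t)$ lie in a compact subset of $H^s$. The equation for $\Pi_Ku_n$ gives $\|u_n(t)-u_n(t')\|_2\les K^{-s}+K^2|t-t'|^{1/4}$ for every $K$. By Ascoli's theorem, a subsequence converges in $C([0,T];H^s)$. By \eqref{mod} it also converges in $L^4([0,T]\times\T^2)$.

By Lemma \ref{operator}(a) and (b), $e^{-itA_{\eps_n}}\to e^{-itA_\eps}$ strongly on $H^{-1/2}$, uniformly for $|t|\le T$. So we can pass to the limit in Duhamel's formula. The limit is unique, hence the whole sequence converges.

This proves (ii). For existence, we apply the same argument with $\eps_n>0$ and smooth data. The corresponding solutions exist globally in $H^2$ by the classical argument of Brezis and Gallouet \cite{BG}, since Lemma \ref{coercive} bounds their $H^1$ norm.

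\smallskip\noindent
\emph{The case $1\le s<2$.} Let $u_n$ be as in (ii), or a constant sequence for (i). By the first case, the $u_n$ exist globally and converge in $C([0,T+1];H^{3/4})$. Thus $F(u_n)$ is bounded in $L^\infty L^2$. By \eqref{mod} and Bernstein's inequality, $u_n$ is bounded in $L^4L^\infty$. Gronwall's lemma gives $\|u_n(t+h)-u_n(t)\|_2\les\|u_n(h)-u_n(0)\|_2$ for $0\le h\le1$ and $t\le T$. By Duhamel's formula,
$$
\|(e^{-ihA}-1)u_n(t)\|_2\les\|(e^{-ihA}-1)u_n(0)\|_2+h .
$$
We square this and integrate against $h^{-1-s}dh$ on $(0,K^{-2})$. By the spectral theorem,
$$
\big\|\min(1,\sqrt A/K)^{2-s}u_n(t)\big\|_{\D^s}\les\big\|\min(1,\sqrt A/K)^{2-s}u_n(0)\big\|_{\D^s}+K^{s-2}.
$$
As before, now with $s'\in(s,2)$, this yields \eqref{tight}. By Lemma \ref{operator}(a), the functions $e^{Y_{\eps_n}}u_n(t)$ then lie in a compact subset of $H^s$. So their continuity in time and their convergence, already known in $L^2$, hold in $H^s$.
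\end{proof}

\begin{Remark}
If $e^{Y_0}u_0\in H^2$, the theorem applies with every $s<2$. It then gives the conclusion of the main theorem of \cite{DW}, with almost sure convergence, and with the deterministic condition $\|u_0\|_{L^2}<\|Q\|_{L^2(\R^2)}$ in the focusing case.
\end{Remark}

\begin{Remark}
We do not treat the endpoint $s=0$. It is not covered by \cite{HK2} either, where the flow without noise is shown not to be locally uniformly continuous in $L^2$. Without noise the threshold $\|Q\|_{L^2(\R^2)}$ is optimal, since there are solutions of this mass which blow up (see \cite{HK2} and the references there). We do not prove that blow-up occurs in the presence of the noise.
\end{Remark}

\begin{thebibliography}{99}
\bibitem{AC} R. Allez and K. Chouk, {\it The continuous Anderson Hamiltonian in dimension two}, arXiv:1511.02718.
\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, {\it Fourier analysis and nonlinear partial differential equations}, Springer, 2011.
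\bibitem{BDH} A. Black, R. Drogin and F. Hern\'andez, {\it Tail bounds for the Dyson series of random Schr\"odinger equations}, arXiv:2502.02566.
\bibitem{B} J. Bourgain, {\it Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I}, Geom. Funct. Anal. 3 (1993), 107--156.
\bibitem{BG} H. Brezis and T. Gallouet, {\it Nonlinear Schr\"odinger evolution equations}, Nonlinear Anal. 4 (1980), 677--681.
\bibitem{BGT} N. Burq, P. G\'erard and N. Tzvetkov, {\it Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126 (2004), 569--605.
\bibitem{CK} M. Christ and A. Kiselev, {\it Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001), 409--425.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, {\it Almost conservation laws and global rough solutions to a nonlinear Schr\"odinger equation}, Math. Res. Lett. 9 (2002), 659--682.
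\bibitem{CET} P. Constantin, W. E and E. Titi, {\it Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994), 207--209.
\bibitem{DLTV} A. Debussche, R. Liu, N. Tzvetkov and N. Visciglia, {\it Global well-posedness of the 2D nonlinear Schr\"odinger equation with multiplicative spatial white noise on the full space}, arXiv:2301.10825.
\bibitem{DW} A. Debussche and H. Weber, {\it The Schr\"odinger equation with spatial white noise potential}, arXiv:1612.02230.
\bibitem{D1} B. Dodson, {\it Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=2$}, Duke Math. J. 165 (2016), 3435--3516.
\bibitem{D2} B. Dodson, {\it Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state}, Adv. Math. 285 (2015), 1589--1618.
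\bibitem{GUZ} M. Gubinelli, B. Ugurcan and I. Zachhuber, {\it Semilinear evolution equations for the Anderson Hamiltonian in two and three dimensions}, arXiv:1807.06825.
\bibitem{HL} M. Hairer and C. Labb\'e, {\it A simple construction of the continuum parabolic Anderson model on $\R^2$}, Electron. Commun. Probab. 20 (2015), no. 43.
\bibitem{HK1} S. Herr and B. Kwak, {\it Strichartz estimates and global well-posedness of the cubic NLS on $\T^2$}, arXiv:2309.14275.
\bibitem{HK2} S. Herr and B. Kwak, {\it Global well-posedness of the cubic nonlinear Schr\"odinger equation on $\T^2$}, arXiv:2502.17073.
\bibitem{KT} H. Koch and N. Tzvetkov, {\it On the local well-posedness of the Benjamin--Ono equation in $H^s(\R)$}, Int. Math. Res. Not. (2003), 1449--1464.
\bibitem{MO} A. Mouzard and E. M. Ouhabaz, {\it A simple construction of the Anderson operator via its quadratic form in dimensions two and three}, preprint, 2023.
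\bibitem{MZ} A. Mouzard and I. Zachhuber, {\it Strichartz inequalities with white noise potential on compact surfaces}, arXiv:2104.07940.
\bibitem{MZ26} A. Mouzard and I. Zachhuber, {\it Nonlinear Schr\"odinger equations with spatial white noise potential on full space for $d\le3$}, arXiv:2604.15226.
\bibitem{T} J. Tropp, {\it User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. 12 (2012), 389--434.
\bibitem{TV1} N. Tzvetkov and N. Visciglia, {\it Two dimensional nonlinear Schr\"odinger equation with spatial white noise potential and fourth order nonlinearity}, Stoch. Partial Differ. Equ. Anal. Comput. 11 (2023).
\bibitem{TV2} N. Tzvetkov and N. Visciglia, {\it Global dynamics of the 2d NLS with white noise potential and generic polynomial nonlinearity}, Comm. Math. Phys. 401 (2023).
\bibitem{W} M. Weinstein, {\it Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983), 567--576.
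\bibitem{Z} I. Zachhuber, {\it Local and global well-posedness of 2d periodic multiplicative stochastic NLS}, arXiv:1911.01982.
\end{thebibliography}

\end{document}
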